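\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\capac}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\md}{\operatorname{mod}}

\title{The Fatou--Julia--Ritt Theorem for Quasiregular Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two permutable quasiregular self-maps of the $d$-sphere, in particular two permutable maps of polynomial type, have the same Julia set whenever their degrees exceed their inner dilatations. We then show that permutable uniformly quasiregular maps with multiplicatively independent degrees are simultaneously quotients of affine maps, of Latt\`es, power or Tchebycheff type. The quotient map can be taken quasiregular, and the affine maps conformal, if $d$ is even, if the Julia set is the whole sphere, or if there are three independent degrees. In the remaining case the same is true unless the four exponentials conjecture fails.
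\end{abstract}
\maketitle

\section{Introduction and Results}

Maps $f$ and $g$ are \emph{permutable}, or \emph{commuting}, if $f\circ g=g\circ f$. For rational functions this equation was solved a century ago. Fatou \cite{Fa} and Julia \cite{Ju} showed that permutable rational functions share their Julia set, and used this to search for all solutions. Their work was completed by Ritt \cite{Ri}, and later by Eremenko \cite{Er} with dynamical methods.

\begin{theorem}[Fatou, Julia, Ritt]\label{classical}
Let $f$ and $g$ be permutable rational functions of degree at least two with no common iterate. After a M\"obius conjugation, both are power maps (up to roots of unity), both are Tchebycheff polynomials (up to sign), or both are Latt\`es maps.
\end{theorem}

All three families are quotients of affine maps of the plane. Dinh and Sibony \cite{DS} extended the theorem to endomorphisms of complex projective space whose degrees are \emph{multiplicatively independent}, that is, have rationally independent logarithms.

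In real dimension $d$ the role of holomorphic maps is played by quasiregular maps. Permutable quasiregular maps were studied by Tsantaris \cite{Ts}. He extended a theorem of Bergweiler and Hinkkanen \cite{BH} to maps of transcendental type, observed that permutable uniformly quasiregular maps of polynomial type have the same Julia set, and left open whether this holds for general maps of polynomial type. Our first result answers that question, for all self-maps of $\Sd=\R^d\cup\{\infty\}$. The inequality $\deg f>K_I(f)$ is the standing hypothesis of the iteration theory of such maps \cite{Be}, and Section \ref{ex} shows that it cannot be relaxed here.

\begin{theorem}\label{A}
Let $f:\Sd\to\Sd$ be quasiregular with $\deg f>K_I(f)$. There is a non-atomic probability measure $\mu_f$ with support $\J(f)$ such that $g^*\mu_f=(\deg g)\mu_f$ for every non-constant quasiregular $g:\Sd\to\Sd$ that commutes with $f$. If also $\deg g>K_I(g)$, then $\mu_f=\mu_g$ and $\J(f)=\J(g)$.
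\end{theorem}

For uniformly quasiregular maps the measure $\mu_f$ is due to Okuyama and Pankka \cite{OP}, and we construct it in the same spirit.

As in the plane, the equality of the Julia sets is a first step towards finding all solutions. Mayer \cite{Ma1,Ma2} constructed uniformly quasiregular analogues of the three families in Theorem \ref{classical}, and it is noted in \cite{Ts} that they give permutable maps. Our main result is a converse.

\begin{definition}
An \emph{affine model} for maps $f_1,\dots,f_k:\Sd\to\Sd$ consists of a discrete group $\Gamma$ of isometries of $\R^d$, a continuous open map $h:\R^d\to\Sd$ whose non-empty fibres are the orbits of $\Gamma$, and expanding affine maps $\hat f_i$ with
\[ f_i\circ h=h\circ\hat f_i\qquad(1\le i\le k).\]
It must be of one of three types. In the \emph{Latt\`es type}, $\Gamma$ is cocompact and $h$ is onto. In the other two, $\Gamma$ and the $\hat f_i$ preserve the hyperplane $\R^{d-1}\times\{0\}$, and $\Gamma$ is cocompact on it. In the \emph{power type}, $\Gamma$ preserves both half-spaces and $h$ omits two points. In the \emph{Tchebycheff type}, $\Gamma$ interchanges them and $h$ omits one point. The model is \emph{quasiregular} if $h$ is quasiregular and the $\hat f_i$ are similarities.
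\end{definition}

\begin{theorem}\label{B}
Let $d\geq3$ and let $f_1,\dots,f_k:\Sd\to\Sd$ be pairwise permutable uniformly quasiregular maps of degree at least two. If two of the degrees are multiplicatively independent, then $f_1,\dots,f_k$ have an affine model. Their Julia set is $\Sd$ in the Latt\`es type and $h(\R^{d-1}\times\{0\})$ otherwise.
\end{theorem}

Maps with a quasiregular model are the maps of the kind introduced by Mayer. Whether the model can be chosen quasiregular leads to a question in number theory.

\begin{theorem}\label{C}
The maps in Theorem \ref{B} have a quasiregular affine model in each of the following cases:
\begin{enumerate}
\item[(i)] the Julia set is $\Sd$;
\item[(ii)] $d$ is even;
\item[(iii)] three of the degrees are multiplicatively independent.
\end{enumerate}
If they have no quasiregular affine model, then there is an irrational $\sigma>0$ such that $(\deg f_i)^\sigma$ is algebraic for every $i$.
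\end{theorem}

The four exponentials conjecture says that no such $\sigma$ exists, so it implies that the model can always be chosen quasiregular. We do not settle this last case unconditionally. We also do not classify maps with dependent degrees, or treat maps of transcendental type.

The closest rigidity theorems for uniformly quasiregular maps are those of Martin and Mayer \cite{MM}, Fletcher and Macclure \cite{FMa}, and Li, Pankka and Zheng \cite{LPZ}. They assume expansion, together with information on the size or shape of the Julia set, or assume that a linearizer is automorphic. Here all of this has to be deduced from permutability.

The plan of studying a Poincar\'e function at a common repelling point goes back to Fatou and Julia, and is also that of \cite{Er,DS}. Limits of local symmetries of Julia sets were used by Levin \cite{Le}. The main difficulty in our setting is that there is no analytic continuation to rely on. We replace it by showing that local symmetries generate compact groups, to which the theorems of Martin \cite{Mar} and Newman \cite{Ne} apply.

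Section 2 collects background material. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections 3, 4 and 5, and Section \ref{ex} contains examples.

\section{Background on quasiregular maps and transformation groups}

Throughout, $\kappa=1/(d-1)$. The letters $c,C$ denote positive constants, and $a\approx b$ means $c\le a/b\le C$. Local statements about $\Sd$ are read in M\"obius charts.

A continuous map $h\in W^{1,d}_{loc}$ is \emph{$K$-quasiregular} if, almost everywhere, $|h'|^d\le K_OJ_h$ and $J_h\le K_I\min_{|v|=1}|h'v|^d$ with $K_O,K_I\le K$. The least admissible $K_I$ is the \emph{inner dilatation} $K_I(h)$. We use the following facts; unless stated otherwise they are in \cite{Rick}.

\begin{enumerate}
\item[(Q1)] A non-constant quasiregular map $h$ is open and discrete. The local index $i(x,h)$ is multiplicative under composition and exceeds one exactly on the closed \emph{branch set} $B_h$. Both $B_h$ and the set $h(B_h)$ of \emph{branch values} have measure zero and topological dimension at most $d-2$. A locally uniform limit $h$ of $K$-quasiregular maps $h_j$ is constant or $K$-quasiregular. In the second case, for large $j$, the map $h_j$ takes each value near $h(x)$ exactly $i(x,h)$ times near $x$, counted with index.
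\item[(Q2)] For $z$ near $x$ we have $|h(z)-h(x)|\le C_x|z-x|^{\beta}$, where $\beta=(i(x,h)/K)^\kappa$. Uniformly bounded $K$-quasiregular maps are locally uniformly H\"older continuous (the Schwarz lemma).
\item[(Q3)] A non-constant quasiregular map $\R^d\to\Sd$ omits finitely many values. The analogues of Montel's theorem and Zalcman's lemma hold for $K$-quasiregular maps \cite{Mi}.
\item[(Q4)] A $K$-quasiconformal map $B(x,2r)\to\R^d$ is quasisymmetric on $B(x,r)$, with a control function of power type depending only on $d$ and $K$ \cite[Chapter 11]{He}.
\item[(Q5)] If $h$ takes each value at most $m$ times, then $\md\mathcal F\le Km\md h(\mathcal F)$ for every path family $\mathcal F$. If each path of a family $\mathcal F'$ has $m$ lifts in $\mathcal F$, at most $i(x,h)$ of which are at a point $x$ at the same time, then $\md\mathcal F'\le(K/m)\md\mathcal F$. If $h:F\to F'$ is proper of degree $m$ and $Y\subset F'$ is compact, then $\capac(F,h^{-1}Y)\approx m\capac(F',Y)$, with constants depending only on $K$. The paths that join, within a shell $r_1<|y|<r_2$, two disjoint continua crossing it have modulus at least $c\log(r_2/r_1)$ \cite[10.12]{Va}.
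\item[(Q6)] Where it is finite and positive, $\log|h|$ satisfies Harnack's inequality and interior H\"older estimates, with constants depending only on $d$ and $K$ \cite[Chapters 6 and 14]{HKM}.
\end{enumerate}

Put $h_*\varphi(y)=\sum_{h(x)=y}i(x,h)\varphi(x)$, and define the pull-back of a measure by $\int\varphi\,d(h^*\mu)=\int h_*\varphi\,d\mu$. For $h:\Sd\to\Sd$ and smooth $\varphi$, the function $h_*\varphi$ is continuous and lies in $W^{1,d}$ \cite[Chapter 14]{HKM}. H\"older's inequality and a change of variables give
\begin{equation}\label{energy}
\|\nabla h_*\varphi\|_d^d\le K_I(h)(\deg h)^{d-1}\|\nabla\varphi\|_d^d .
\end{equation}
Moreover $J_h\in L^{1+\varepsilon}$ for some $\varepsilon>0$ \cite{IM}.

Following \cite{Be}, the \emph{Julia set} $\J(f)$ consists of the points $x$ such that $\Sd\setminus\bigcup_{n\geq1}f^n(V)$ has capacity zero for every neighbourhood $V$ of $x$. A map of polynomial type is extended by $f(\infty)=\infty$.

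A map $f$ is \emph{uniformly quasiregular} if all its iterates are $K$-quasiregular for one $K$. If $\deg f\ge2$, then $\J(f)$ is the set where the iterates are not normal, and its complement is the \emph{Fatou set}. The Julia set is perfect and has positive Hausdorff dimension \cite{FN}. It is covered by the forward images of any open set that meets it. On an invariant Fatou component, either the iterates converge to an attracting fixed point, or all orbits tend to the boundary, or $f$ is injective; see \cite[Propositions 4.6 and 4.9]{HMM} and \cite[Theorem 2.3]{FM}.

We need four results on groups.
\begin{enumerate}
\item[(G1)] A locally compact group acting effectively by quasiconformal homeomorphisms on a domain is a Lie group \cite{Mar}.
\item[(G2)] If a compact Lie group acts effectively on a connected manifold, then only the identity fixes a non-empty open set pointwise \cite{Ne}.
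\item[(G3)] Let $\alpha_\tau$ be a continuous one-parameter group of automorphisms of a Lie group $G_1$, preserving a compact subgroup $M$. Suppose that $\alpha_\tau(\gamma)M\to M$ as $\tau\to-\infty$ for all $\gamma$. Then $N=\{\gamma:\alpha_\tau(\gamma)\to1\}$ is a closed, simply connected nilpotent subgroup and $G_1=N\rtimes M$ \cite{HS}.
\item[(G4)] Let $N$ be simply connected nilpotent and $M\subset\operatorname{Aut}N$ compact. A discrete cocompact subgroup of $N\rtimes M$ meets $N$ in a lattice, which has finite index in it \cite{Au}.
\end{enumerate}

\begin{lemma}\label{round}
Let $h:B(x,4r)\to\R^d$ be $K$-quasiregular and take each value at most $m$ times. Put $\rho=\max_{|z-x|\le r}|h(z)-h(x)|$. Then
\[B(h(x),c\rho)\subset h(B(x,r))\quad\text{and}\quad h(B(x,2r))\subset B(h(x),C\rho),\]
where $c$ and $C$ depend only on $d,K,m$.
\end{lemma}
\begin{proof}
Let $\rho'$ be the corresponding maximum for $2r$. By the maximum principle, $\{|h-h(x)|>\rho'/2\}$ contains a path from $|z-x|=2r$ to $|z-x|=3r$. The paths in $B(x,4r)$ joining it to $B(x,r)$ have modulus at least $c$, and their images cross the shell $\rho<|y-h(x)|<\rho'/2$. So (Q5) bounds $\rho'/\rho$. The normalized maps $(h(x+rz)-h(x))/\rho$ therefore form a normal family on $B(0,2)$. Its limits are non-constant, hence open, and this gives the first inclusion.
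\end{proof}

\begin{lemma}\label{orbit}
Suppose that a Lie group $H$ acts simply transitively on a domain $\Omega\subset\R^d$ by $K$-quasiconformal maps. Then an orbit map $H\to\Omega$ is quasiconformal for any left-invariant Riemannian metric on $H$.
\end{lemma}
\begin{proof}
Let $\Phi:\Omega\to H$ be its inverse. For $\varphi\in C_0^\infty(\Omega)$ and $\eta\in C_0^\infty(H)$ consider $x\mapsto\int\eta(\gamma)\varphi(\gamma x)\,d\gamma$, with right Haar measure. These functions belong to $W^{1,d}_{loc}(\Omega)$, are smooth when read on $H$, separate points, and are permuted by the action. If a non-zero tangent vector of $H$ annihilated them all, so would the left-invariant field extending it, and they would not separate points. Hence they provide local coordinates on $H$, and $\Phi\in W^{1,d}_{loc}$.

A homeomorphism of this class maps null sets to null sets. So $J_\Phi\ne0$ on a set of positive measure, and $|\Phi'|^d\le C|J_\Phi|$ on some set $X$ of positive measure. By equivariance the same inequality, with a larger constant independent of $\gamma$, holds almost everywhere on each $\gamma X$. Let $X'$ be the set where it fails. By Fubini's theorem $\{\gamma:\gamma x\in X'\}$ is Haar null for some $x\in X$, and so for all $x$ by transitivity. By Fubini's theorem again, $X'$ is null.
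\end{proof}

\section{Proof of Theorem \ref{A}}

\begin{proof}[Proof of Theorem \ref{A}]
Write $\langle\varphi\rangle$ for the mean of $\varphi$ over $\Sd$. For a non-constant quasiregular $g$ we have $\langle g_*\varphi\rangle=\langle\varphi J_g\rangle$ and $\langle J_g\rangle=\deg g$. Since $J_g\in L^{1+\varepsilon}$, the Sobolev--Poincar\'e inequality gives, for continuous $\varphi\in W^{1,d}$,
\begin{equation}\label{mean}
|\langle g_*\varphi\rangle-\deg g\,\langle\varphi\rangle|\le C_g\|\nabla\varphi\|_d .
\end{equation}
Let $\varphi$ be smooth and put $\varphi_n=(\deg f)^{-n}f^n_*\varphi$. By \eqref{energy}, $\|\nabla\varphi_n\|_d\le\theta^n\|\nabla\varphi\|_d$, where $\theta^d=K_I(f)/\deg f<1$. Applying \eqref{mean} to $f$ and $\varphi_n$, we see that $\langle\varphi_n\rangle$ converges. The limit is a positive functional of $\varphi$, so it equals $\int\varphi\,d\mu_f$ for a probability measure $\mu_f$, and
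\begin{equation}\label{sob}
\Big|\int\varphi\,d\mu_f-\langle\varphi\rangle\Big|\le C\|\nabla\varphi\|_d .
\end{equation}
By approximation, the convergence holds for all continuous $\varphi$, and \eqref{sob} holds for all continuous $\varphi\in W^{1,d}$. In particular $\mu_f$ vanishes on compact sets of capacity zero, and so has no atoms.

If $g$ commutes with $f$, then $g_*$ commutes with $f_*$. Thus \eqref{mean} gives, for smooth $\varphi$,
\[\int g_*\varphi\,d\mu_f=\lim_n\langle g_*\varphi_n\rangle=\deg g\int\varphi\,d\mu_f ,\]
that is, $g^*\mu_f=(\deg g)\mu_f$. Taking $g=f$ shows that the support of $\mu_f$ is completely invariant under $f$. It has positive capacity. So the forward images of any neighbourhood of a point of $\J(f)$ meet it, and it contains $\J(f)$.

Conversely, let $V$ be an open set that meets the support. Choose a smooth $\varphi\ge0$ supported in $V$ with $\int\varphi\,d\mu_f>0$. The functions $\varphi_n$ vanish on the compact set $\Sd\setminus\bigcup_nf^n(V)$ and converge in $W^{1,d}$ to a positive constant. This set therefore has capacity zero. Hence the support is $\J(f)$.

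Finally suppose that $\deg g>K_I(g)$, and put $\psi_n=(\deg g)^{-n}g^n_*\varphi$. Then $\int\varphi\,d\mu_f=\int\psi_n\,d\mu_f$. By \eqref{sob} this equals $\langle\psi_n\rangle+o(1)$, which tends to $\int\varphi\,d\mu_g$. So $\mu_f=\mu_g$, and the Julia sets agree.
\end{proof}

\section{Proof of Theorem \ref{B}}

Let $\cS$ be the semigroup generated by $f_1,\dots,f_k$ and the identity. Since the generators commute, all its elements are $K$-quasiregular for one $K$. Apply Theorem \ref{A} to high iterates. The $f_i$ have a common Julia set $J$, which is the support of a non-atomic probability measure $\mu$ with
\[t^*\mu=(\deg t)\,\mu\qquad(t\in\cS).\]
Put $s=f_1\circ\dots\circ f_k$. Every $t\in\cS$ is a factor of an iterate of $s$. We call a point of $J$ \emph{regular} if it is not a branch value of any $t\in\cS$. Preimages of regular points are regular.

\subsection{A common repelling point}

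We know of no published proof that every uniformly quasiregular map has a repelling periodic point, so we prove what we need. The argument follows the rescaling method of Schwick \cite{Sc}, used for quasiregular maps by Siebert \cite{Si}.

For $x_0\in J\cap\R^d$ let $\cZ(x_0)$ be the set of non-constant maps, defined on balls, that are locally uniform limits of sequences $s^{n_j}\circ T_j$, where $T_j(z)=x_j+\rho_jz$, $x_j\to x_0$ and $\rho_j\to0$. By (Q3), the image of some member meets $J$. The class is closed under restriction, composition with $s$ on the left, composition with maps $z\mapsto v+rz$ on the right, and non-constant limits.

\begin{lemma}\label{unbranched}
If $\Psi\in\cZ(x_0)$, then the points at which $\Psi$ is locally injective are dense in $\Psi^{-1}(J)$.
\end{lemma}
\begin{proof}
Call $m$ admissible if some $\Psi\in\cZ(x_0)$ has index at least $m$ at every point of $Y=\Psi^{-1}(J)$, and $Y\neq\emptyset$. We must show that $2$ is not admissible. If $m$ is admissible, then by (Q2) each set $s^l(\Psi(Y))$ has Hausdorff dimension at most $d(K/m)^\kappa$. These sets cover $J$, which has positive dimension, so the admissible numbers are bounded. It therefore suffices to show that $m^2$ is admissible whenever $m$ is.

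Let $\Psi=\lim s^{n_j}\circ T_j$ be as above. Choose $l$ and $v\in Y$ such that $\Phi=s^l\circ\Psi$ maps $v$ to $x_0$. Let $\Delta$ be a small ball centred at $v$. Choose $v_j\to v$ with $\Phi(v_j)=T_j(v)$, and let $r_j$ be maximal with $\Phi(B(v_j,2r_j))\subset T_j(\Delta)$. Then $r_j\to0$. By Lemma \ref{round}, a subsequence of
\[P_j(z)=T_j^{-1}\circ\Phi(v_j+r_jz)\]
converges on $B(0,2)$ to a non-constant map $P$ with $P(0)=v$. The map $\Psi\circ P=\lim s^{n_j}\circ\Phi(v_j+r_j\,\cdot)$ belongs to $\cZ(x_0)$ and sends $0$ into $J$.

Suppose that $\Psi(P(z))\in J$. By (Q1) there are $z_j\to z$ with $v_j+r_jz_j\in Y$. Thus $i(z_j,P_j)\ge m$, and so $i(z,P)\ge m$. Also $P(z)\in Y$. Hence $i(z,\Psi\circ P)\ge m^2$.
\end{proof}

\begin{lemma}\label{repelling}
Regular points are dense in $J$. The map $s$ has a repelling periodic point $p$ such that the points $y$ with $s^n(y)=p$ and $i(y,s^n)=1$ for some $n$ are dense in $J$.
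\end{lemma}
\begin{proof}
Lemma \ref{unbranched}, applied to the maps $s^{n+l}\circ\Psi$, shows that $s^n$ is not branched on a non-empty relatively open subset of $J$. Suppose that such a subset consisted of branch values of $s^n$, and take in it a point $y$ with the largest number of distinct preimages. Each nearby point of $J$ has exactly one preimage near each preimage of $y$. So the index of $s^n$ is constant on $J$ near a branch point, a contradiction. By Baire's theorem, regular points are dense.

Let $x_0\in\R^d$ be regular. By Lemma \ref{unbranched} some $\Psi\in\cZ(x_0)$ is injective and has an image that meets $J$. Composing with an iterate of $s$ and restricting, we may assume that the image contains $x_0$. For large $j$ the map $s^{n_j}$ then has an inverse branch $\beta_j$ on a fixed ball $\Delta$ around $x_0$, and $\beta_j\to x_0$ uniformly.

Fix $\beta=\beta_j$ with $\overline{\beta(\Delta)}\subset\Delta$. The iterates $\beta^n$ are uniformly quasiconformal and $\mu(\beta^n(\Delta))\to0$, so no subsequence has a non-constant limit. Hence $\beta^n$ converges uniformly to a point $p\in J$, which is a repelling periodic point of $s$. Finally, $\beta_j(p)\to x_0$, and every open set meeting $J$ contains an unbranched preimage of $x_0$. This gives the last assertion.
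\end{proof}

Replace $s$ by the iterate that has $\beta$ as an inverse branch. By \cite[Section 6]{HMM} there are a quasiregular map $L:\R^d\to\Sd$ and a quasiconformal map $A:\R^d\to\R^d$ such that
\[s\circ L=L\circ A,\qquad L(0)=p,\qquad A(0)=0,\]
$L$ is injective near $0$, and $A^{-n}\to0$ locally uniformly. (If $p=0$, and $\rho_n$ is the diameter of the image under $\beta^n$ of a small ball around $p$, then $L$ and $A$ are subsequential limits of $s^n(\rho_nz)$ and $s(\rho_nz)/\rho_n$.) Since $L=s^n\circ L\circ A^{-n}$, the map $L$ is locally injective at every preimage of a regular point.

Let $Z$ be the finite set of values omitted by $L$. We have $s^{-1}(Z)\subset Z$, while every value of $L$ has an infinite backward orbit under $s$. So $Z$ is the set of points with finite backward orbit. It consists of periodic points, is disjoint from $J$, and satisfies $t^{-1}(Z)=Z$ for all $t\in\cS$.

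\begin{lemma}\label{common}
The point $p$ is periodic for every $f_i$.
\end{lemma}
\begin{proof}
The points $t(p)$, $t\in\cS$, are fixed by $s$. If there are finitely many of them, each $f_i$ permutes them, because it is a factor of $s$. Otherwise, let $t_j(p)$ be distinct points converging to $y$.

Fix a small $\varepsilon>0$. Let $n_j\in\mathbb Z$ be least such that $R_j=t_j\circ L\circ A^{-n_j}$ maps $B(0,1)$ onto a set of diameter at most $\varepsilon$. Since $s\circ R_j=R_j\circ A$, the $R_j$ are normal on $\R^d$. A limit $R$ is non-constant by the minimality of $n_j$, and satisfies $s\circ R=R\circ A$ and $R(0)=y$.

Take balls $V'\subset V$ around $0$ with $A(V')\subset V$ and $R^{-1}(y)\cap\overline V=\{0\}$. If $z\in V'\setminus\{0\}$ and $s$ fixes $R(z)$, then $R(z)=R(A^nz)$ for all $n\ge0$. Hence $R(z)$ lies in the compact set $R(\overline V\setminus V')$, which does not contain $y$. So $y$ is an isolated fixed point of $s$, a contradiction.
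\end{proof}

Replacing $s$ and $A$ by iterates, we may assume that $s=f_1^q\circ\dots\circ f_k^q$ and that each $f_i^q$ fixes $p$. The germ $L^{-1}\circ f_i^q\circ L$ at $0$ commutes with $A$. It therefore extends to a quasiconformal map $A_i$ of $\R^d$ with $f_i^q\circ L=L\circ A_i$.

\subsection{The Julia set is homogeneous}

Put $E=L^{-1}(J)$, $\Omega=\R^d\setminus E$ and $\nu=L^*\mu$. Then $\nu$ is a non-atomic Radon measure with support $E$ and infinite total mass.

Let $\cP_0$ be the set of quasiconformal maps $\psi$ between domains in $\R^d$ such that
\[t\circ L\circ\psi=t'\circ L\qquad\text{for some }t,t'\in\cS .\]
Let $\cP$ be the set of homeomorphisms between domains that are, on each relatively compact subdomain, uniform limits of elements of $\cP_0$. Because $\cS$ is commutative, both sets are closed under restriction, inversion and composition. The dilatations of their elements are uniformly bounded.

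Every $\psi\in\cP$ preserves $E$. If its domain meets $E$, there is a number $\chi(\psi)>0$ with $\nu(\psi(Y))=\chi(\psi)\nu(Y)$ for all Borel subsets $Y$ of the domain. For $\psi\in\cP_0$ it equals $\deg t'/\deg t$. The function $\chi$ is multiplicative and continuous. Let $G$ be the group of the elements of $\cP$ that are defined on all of $\R^d$.

Suppose that maps $\psi_j\in\cP$ are defined on domains exhausting $\R^d$, and that $\psi_j(x_j)$ is bounded for some bounded sequence $x_j$. By (Q4), along a subsequence, either the $\psi_j$ converge to a constant, or they converge to an element of $G$, or the images of a fixed ball exhaust $\R^d$. In these three cases $\chi(\psi_j)$ tends to $0$, to a positive number, and to $\infty$, respectively. We call this the \emph{compactness principle}. It shows in particular that if $\gamma\in G$ fixes $w$ and $\chi(\gamma)<1$, then $\gamma^n\to w$ locally uniformly.

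\begin{lemma}\label{structure}
The group $G$ is a Lie group of the form $N\rtimes(M\times\{\delta_\tau\}_{\tau\in\R})$. Here $N$ is simply connected and nilpotent, $M$ is compact, $M$ and the one-parameter group $\delta_\tau$ fix $0$, and $\chi(\delta_\tau)=e^\tau$. The subgroup $\ker\chi=N\rtimes M$ acts properly on $\R^d$. Conjugation by $\delta_\tau$ acts on the Lie algebra of $N$ as $e^{\tau D}$, where all eigenvalues of $D$ have positive real part.
\end{lemma}
\begin{proof}
By the compactness principle, $G$ is locally compact, $\ker\chi$ acts properly, and $\chi$ is proper on the stabilizer $G_0$ of $0$. By (G1), $G$ is a Lie group. The numbers $\chi(A_i)=(\deg f_i)^q$ generate a dense subgroup of $(0,\infty)$, since two of the degrees are independent. Hence $\chi(G_0)=(0,\infty)$.

The group $M=G_0\cap\ker\chi$ is compact. Averaging over $M$ a vector in the Lie algebra of $G_0$, we obtain a one-parameter group $\delta_\tau\subset G_0$ that commutes with $M$ and has $\chi(\delta_\tau)=e^\tau$. For $\gamma\in\ker\chi$ we have $\delta_\tau\gamma\delta_{-\tau}(0)\to0$ as $\tau\to-\infty$. Now apply (G3).
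\end{proof}

Write $H=N\rtimes\{\delta_\tau\}$. The orbit $N(0)=G(0)$ is closed and homeomorphic to $N$. Let $x\notin N(0)$, and let $x^*$ be a nearest point of $N(0)$. Then we can write
\begin{equation}\label{normal}
x=\gamma(x'),\qquad\gamma\in H,\quad\gamma(0)=x^*,\quad|x'|=1,\quad\dist(x',N(0))\ge c .
\end{equation}
The last inequality follows from quasisymmetry.

\begin{lemma}\label{transitive}
$E=N(0)$.
\end{lemma}
\begin{proof}
We first claim that if maps $\theta_j\in\cP$ converge to the identity on a ball around $0$, then $\theta_j(0)\in N(0)$ for large $j$. Suppose not, and write $\theta_j(0)=\gamma_j(w_j)$ as in \eqref{normal}. The maps
\[\gamma_j^{-1}\circ\theta_j\circ\delta_{-1}\circ\theta_j^{-1}\circ\gamma_j\]
are defined on domains exhausting $\R^d$, because $\theta_j(0)\to0$. They fix $w_j$ and have $\chi=e^{-1}$. A subsequence converges to some $\gamma\in G$ that has $\chi(\gamma)<1$ and fixes a point $w\notin N(0)$. But then $\gamma^n(0)\to w$, although $N(0)$ is closed and $G$-invariant. This proves the claim.

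By Lemma \ref{repelling}, the points $v=\psi(0)$ with $\psi\in\cP_0$ are dense in $E$. Suppose that such a point lies outside $N(0)$. An element of $H$ that fixes $v$ has $\chi=1$, by the argument just given. It then lies in a compact subgroup of $N$, and so is trivial. By the claim, $\gamma\mapsto\psi^{-1}(\gamma(v))$ is therefore a continuous injection of a neighbourhood of the identity in $H$ into $N(0)$. This is impossible, since $\dim H=\dim N+1$.
\end{proof}

Every ball centred on $E$ is thus comparable to the image of $B(0,1)$ under an element of $G$. It follows that
\begin{equation}\label{doubling}
\nu(B(x,2r))\le C\nu(B(x,r)),\qquad\nu(B(x,r/C))\le\tfrac12\nu(B(x,r))\qquad(x\in E).
\end{equation}
On compact subsets of $E$, the measure of a small ball therefore lies between two positive powers of its radius. If $E\ne\R^d$, it also follows that $E$ is porous: every ball $B(x,r)$ contains a point at distance at least $cr$ from $E$.

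\subsection{The Fatou set}

In this subsection we assume that $E\ne\R^d$.

\begin{lemma}\label{fatou}
Each component $F$ of the Fatou set contains exactly one point $w$ of $Z$, and $s^n\to w$ on $F$.
\end{lemma}
\begin{proof}
The group $G$ has finitely many components. Enlarging $q$, we may assume that each $A_i$ lies in the identity component, and so preserves every component of $\Omega$. Each $F$ contains the image of such a component under $L$. So every Fatou component is invariant, and hence completely invariant, under every $f_i^q$. In particular $s$ is not injective on $F$.

We show next that no orbit in $F$ tends to $J$. Choose a compact $X\subset E$ with $L(X)=J$. Near $X$ the map $L$ has bounded multiplicity. For $x\in X$ and small $r$ let $\rho(r)=\max_{|z-x|\le r}|L(z)-L(x)|$. Lemma \ref{round} and the Schwarz lemma give $\rho(2r)\le C\rho(r)$ and $\rho(r/C)\le\rho(r)/2$. Together with \eqref{doubling} they give $\mu(B(L(x),\rho(r)))\approx\nu(B(x,r))$. Hence $\mu$ also satisfies \eqref{doubling} for small balls centred on $J$, and
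\[cr^Q\le\mu(B(y,r))\le Cr^\eta\qquad(y\in J,\ r\le1)\]
for some $Q,\eta>0$. Let $y\in J$ and $m=i(y,s^n)$. For small $r$ we have $\mu(B(y,r))\le m\,\mu(s^n(B(y,r)))$. Letting $r\to0$ and using (Q2), we get $(m/K)^\kappa\le Q/\eta$. So these indices are bounded independently of $y$ and $n$.

For $y\in F$ put $b(y)=\mu(B(y,2\dist(y,J)))>0$. Fix $n$ and let $y$ be close to $J$. Then the multiplicity of $s^n$ on $B(y,4\dist(y,J))$ is bounded independently of $n$, and $s^n$ maps $B(y,\dist(y,J))$ into $F$. By Lemma \ref{round}, it maps $B(y,2\dist(y,J))$ into $B(s^n(y),C\dist(s^n(y),J))$. The doubling property of $\mu$ now gives
\[(\deg s)^n\,b(y)\le C\,b(s^n(y)),\]
with $C$ independent of $n$. For a suitable $n$ we thus have $b(s^n(y))\ge2b(y)$ whenever $y$ is close to $J$. Since $b\le1$, no orbit tends to $J$.

Hence $F$ is the basin of an attracting fixed point $w$, which is then fixed by every $f_i^q$. The set of $y\in F$ with $s^n(y)=w$ for some $n$ is closed and discrete in $F$, and is completely invariant under each $f_i^q$. Its preimage under $L$ is therefore closed and discrete in $\Omega$, and invariant under the group generated by the $A_i$.

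This group contains elements $\gamma_j$ for which the numbers $\chi(\gamma_j)$ are distinct and tend to $1$. If $L(x)=w$, then the points $\gamma_j(x)$ stay in a compact subset of $\Omega$, so two of them coincide. Then an element with $\chi\neq1$ fixes both $0$ and $x$, which is impossible. So $w\in Z$. The points of $Z$ are periodic, so $F$ contains no other.
\end{proof}

\begin{lemma}\label{green}
There is a positive, locally H\"older continuous function $u$ on $\Sd\setminus(J\cup Z)$ with $u\circ t=(\deg t)^\kappa u$ for all $t\in\cS$. Near each $w\in Z$ we have $u(y)\approx\log(1/|y-w|)$.
\end{lemma}
\begin{proof}
On the Fatou component of $w\in Z$ put $u_0=\log|\phi_w|$, where $\phi_w$ is a M\"obius map sending $w$ to $\infty$ and $p$ to $0$. Put $u_t=u_0\circ t$, and write $t\to\infty$ when the exponents of all the generators tend to infinity. The family $\cS$ is normal on the Fatou set and preserves $Z$. By Lemma \ref{fatou}, $u_t\to\infty$ locally uniformly as $t\to\infty$, so (Q6) applies. We claim that eventually
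\begin{equation}\label{growth}
u_t\approx(\deg t)^\kappa\quad\text{on any given compact subset of }F\setminus\{w\}.
\end{equation}

The map $t:F\to t(F)$ is proper of degree $\deg t$, because $t(w)$ has no preimage other than $w$. For the same reason, $Y_\lambda=\{y\in F:u_t(y)\ge\lambda\}$ is connected for large $\lambda$. Since $J$ contains a non-degenerate continuum, (Q5) gives $\capac(F,Y_\lambda)\approx\deg t\cdot\lambda^{1-d}$. Let $V\subset F$ be a closed ball around $w$. If $\lambda=\min_{\partial V}u_t$, then $V\subset Y_\lambda$ by the minimum principle. If $\lambda>\max_{\partial V}u_t$, then $Y_\lambda\subset V$. Hence
\[c\min_{\partial V}u_t\le(\deg t)^\kappa\le C\max_{\partial V}u_t,\]
and Harnack's inequality gives \eqref{growth}.

Define $u=\limsup_{t\to\infty}(\deg t)^{-\kappa}u_t$. The functional equation is immediate, and \eqref{growth} and (Q6) give positivity and H\"older continuity. A point $y\ne w$ close to $w$ equals $s^n(y')$, with $n$ large and $y'\in s^{-1}(V)\setminus V$. So both $u(y)$ and $u_0(y)$ are comparable to $(\deg s)^{n\kappa}$.
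\end{proof}

Put $U=u\circ L$ on $\Omega$ and $U=0$ on $E$. For $\psi\in\cP_0$, and then by continuity for $\psi\in\cP$, we have
\begin{equation}\label{U}
U\circ\psi=\chi(\psi)^\kappa\,U .
\end{equation}
This also defines $\chi(\psi)$ when the domain of $\psi$ misses $E$. By \eqref{normal},
\begin{equation}\label{Usize}
U(x)^{d-1}\approx\nu(B(x^*,|x-x^*|))\qquad(x\in\Omega).
\end{equation}
So $U$ is continuous on $\R^d$, and $u$ is bounded outside any neighbourhood of $Z$. By \eqref{U} and Lemma \ref{structure}, $G$ acts properly on $\Omega$.

\subsection{Local symmetries are global}

For a set $Y$ put $\omega(Y)=\nu(Y)$ if $E=\R^d$, and $\omega(Y)=(\operatorname{osc}_YU)^{d-1}$ otherwise. In both cases $\omega$ is monotone and $\omega(\psi(Y))=\chi(\psi)\omega(Y)$ for $\psi\in\cP$. For $x$ in a compact set and $r\le1$ we have
\begin{equation}\label{gauge}
cr^Q\le\omega(B(x,r))\le Cr^\eta,
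\end{equation}
with new exponents $Q,\eta>0$. If $E=\R^d$, this follows from \eqref{doubling}.

If $E\neq\R^d$, the upper bound follows from \eqref{Usize} when $\dist(x,E)\le\sqrt r$. Otherwise it follows from \eqref{normal}, (Q4) and the H\"older continuity of $U$ near $x'$. For the lower bound, porosity and \eqref{Usize} give a point $z\in B(x,r/2)$ with $U(z)\ge cr^{Q'}$. By \eqref{U}, $U$ oscillates by at least $cr^{Q'}$ on the arc $\{\delta_\tau(z):0\le\tau\le1\}$. By (Q4), each $\delta_\tau(B(x,r))$ contains a ball of radius $cr^{Q''}$ centred at $\delta_\tau(z)$. On this ball the oscillation of $U$ is at most $e^\kappa$ times its oscillation on $B(x,r)$. Since $Cr^{-dQ''}$ such balls suffice to cover the arc, the lower bound follows.

\begin{lemma}\label{compact}
Let $\Sigma$ be a set of elements of $\cP$ that fix a point $x$, have $\chi=1$, and are defined, together with their inverses, on a ball $B(x,R)$. Then $\Sigma$ generates a group of homeomorphisms of some domain $O\ni x$, and the closure of this group is a compact Lie group contained in $\cP$.
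\end{lemma}
\begin{proof}
Let $\rho$ be small. Suppose that $\psi\in\cP$ is defined on $B(x,\rho)$, fixes $x$ and has $\chi(\psi)=1$. Cover a radius of this ball by the balls $B_j$, $j\ge0$, of radius $2^{-j-1}\rho$, centred at distance $(1-2^{-j})\rho$ from $x$. By (Q4), $\psi(B_j)$ contains a ball of radius comparable to its diameter, centred at the image of the centre. Also $\omega(\psi(B_j))=\omega(B_j)$. By \eqref{gauge} and induction on $j$, the sets $\psi(B_j)$ stay near $x$ and satisfy $\diam\psi(B_j)\le C(2^{-j}\rho)^{\eta/Q}$. Summing, we obtain
\begin{equation}\label{noloss}
\psi(B(x,\rho))\subset B(x,C\rho^{\eta/Q}).
\end{equation}

Choose $\rho$ with $C\rho^{\eta/Q}<R$. By \eqref{noloss} and induction on the length, every word in $\Sigma^{\pm1}$ is defined on $B(x,\rho)$ and maps it into $B(x,R)$. For small $\rho'$, the union $O$ of the images of $B(x,\rho')$ under all words is a domain in $B(x,\rho)$ that is invariant under all words. On $O$ the words form a normal family of uniformly quasiconformal maps that fix $x$. Their limits preserve $\omega$, and so are non-constant. The closure is therefore a compact group, and (G1) applies.
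\end{proof}

\begin{lemma}\label{liouville}
\begin{enumerate}
\item[(i)] Two elements of $\cP$ that have the same domain and agree on a non-empty open set are equal.
\item[(ii)] An element of $\cP$ whose domain meets $E$ is the restriction of an element of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x$ be a limit point, in the domain, of the interior of the set where $\psi_1=\psi_2$. Apply Lemma \ref{compact} to $\psi_1^{-1}\circ\psi_2$ at $x$. By (G2), this map is the identity near $x$. So the interior is both open and closed in the domain.

(ii) By Lemma \ref{transitive}, after composing with elements of $G$ we may assume that $\psi(0)=0$ and $\chi(\psi)=1$. Apply Lemma \ref{compact} to $\Sigma=\{\delta_\tau\psi\delta_{-\tau}:\tau\ge0\}$, and let $\mathcal K$ be the resulting compact Lie group acting on $O$. By (i), an element of $\mathcal K$ is determined by its germ at $0$. Conjugation by $\delta_1$ maps $\Sigma$ into itself, and so induces an injective continuous endomorphism of $\mathcal K$. It preserves the dimension and the number of components, and is therefore onto.

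Hence for every $n$ there is $\psi_n\in\mathcal K$ with $\psi=\delta_n\psi_n\delta_{-n}$ near $0$. The right-hand sides are defined on the domains $\delta_n(O)$, which exhaust $\R^d$. By the compactness principle a subsequence converges to an element of $G$, and by (i) this element extends $\psi$.
\end{proof}

\begin{lemma}\label{galois}
The group $\Gamma=\{\gamma\in G:L\circ\gamma=L\}$ is discrete and cocompact in $N\rtimes M$, and its orbits are the fibres of $L$. For each $i$ there is $\hat f_i\in G$ with $f_i\circ L=L\circ\hat f_i$.
\end{lemma}
\begin{proof}
Let $t\in\cS$, and let $x,x'$ be points for which $t(L(x))=L(x')$ is regular. There is a germ in $\cP_0$ that sends $x$ to $x'$ and satisfies $L\circ\psi=t\circ L$. By Lemma \ref{liouville}(ii) it extends to some $\gamma\in G$. The complement of $B_{t\circ L}\cup\gamma^{-1}(B_L)$ is connected. On it, Lemma \ref{liouville}(i), applied to $\gamma$ and to local branches of $L^{-1}\circ t\circ L$, shows that the identity $L\circ\gamma=t\circ L$ propagates. So this identity holds on $\R^d$. Taking $t=f_i$ gives $\hat f_i$. Taking $t=\mathrm{id}$ shows that $\Gamma$ is transitive on the fibre over each regular point.

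The group $\Gamma$ preserves $\nu$, so it lies in $N\rtimes M$. It is discrete because $L$ is injective near $0$. Let $X\subset E$ be compact with $L(X)=J$. The closed set $\Gamma X$ contains all preimages of regular points, so it equals $E$. Thus $\Gamma$ is cocompact.

The induced map $\overline L:\R^d/\Gamma\to\Sd\setminus Z$ is proper. This is clear if $E=\R^d$. Otherwise it holds because, by \eqref{normal} and \eqref{U}, each set $\{U\le C\}$ is covered by the $N$-translates of a compact set. So $\overline L$ is a covering over the connected set $\Sd\setminus(Z\cup L(B_L))$. It has only one sheet, as we see over a regular point. Being open, $\overline L$ is then injective everywhere.
\end{proof}

\subsection{The affine model}

Let $\pi:G\to M$ be the projection, and put $\Lambda=\Gamma\cap N$. Note that $A_i\Gamma A_i^{-1}\subset\Gamma$ and $A\Gamma A^{-1}\subset\Gamma$.

\begin{lemma}\label{lattice}
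The group $\pi(\Gamma)$ is finite, and so $\Lambda$ is a lattice in $N$ of finite index in $\Gamma$.
\end{lemma}
\begin{proof}
Let $M'$ be the centralizer of $N$ in $M$. By (G4), $\Gamma'=\Gamma\cap(N\times M')$ has finite index in $\Gamma$, and projects with finite kernel onto a lattice in $N$. So $\Gamma'$ is finitely generated and virtually nilpotent, and the identity component $\mathbb T$ of $\overline{\pi(\Gamma')}$ is a torus. The subgroup $\Gamma''=\Gamma'\cap\pi^{-1}(\mathbb T)$ has finite index.

The element $\pi(A)$ normalizes $\mathbb T$, so some power of it centralizes $\mathbb T$. Conjugation by the same power of $A$ is an endomorphism $\alpha$ of $\Gamma''$ with $\pi\circ\alpha=\pi$. Tensored with $\R$, the abelianization of $\Gamma''$ is $N/[N,N]$, on which all eigenvalues of $\alpha$ have modulus greater than one. So $\alpha-1$ has finite cokernel on the abelianization. The homomorphism $\pi:\Gamma''\to\mathbb T$ factors through this cokernel.
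\end{proof}

Put $\Gamma_\tau=\delta_{-\tau}\Gamma\delta_\tau$ and $\Lambda_\tau=\delta_{-\tau}\Lambda\delta_\tau$. The measure $\nu$ is a Haar measure on $N\cong E$. Hence $\operatorname{tr}D=1$, and $\Lambda_\tau$ has covolume $ce^{-\tau}$.

\begin{lemma}\label{shape}
Suppose that $E\ne\R^d$. Then $N\cong\R^{d-1}$, the set $\Omega$ has two components $\Omega_\pm$, and $H$ acts simply transitively on each. Moreover,
\begin{equation}\label{short}
|e^{-\tau D}\lambda|\ge ce^{-\kappa\tau}\qquad\text{for all }\lambda\in\Lambda\setminus\{0\}\text{ and all large }\tau .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Omega_+$ be a component of $\Omega$. It is mapped by $L$ into the basin of a point of $Z$, which we place at $0$. Fix a compact neighbourhood $Y$ of the identity in $N$, and a large constant $\tau_0$. Let $C_1,C_2\subset\Omega_+$ be continua, each meeting both $\{U=1\}$ and $\{U=e^{\kappa\tau_0}\}$. Let $\tau$ be large, and suppose that $C_1\cap\Gamma_\tau C_2=\emptyset$.

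By Lemma \ref{green} and \eqref{U}, the images of $C_1$ and $C_2$ under $L\circ\delta_\tau$ both cross a shell around $0$ with $\log(r_2/r_1)\ge ce^{\kappa\tau}$. By (Q5), the paths joining them in this shell have modulus at least $ce^{\kappa\tau}$. The map $L\circ\delta_\tau$ is the quotient map by $\Gamma_\tau$, so each such path lifts to a path from $C_1$ to $\Gamma_\tau C_2$. The translates of the lift by $\Lambda_\tau\cap Y$ are at least $ce^\tau$ further lifts. They satisfy the condition in (Q5), since the index at a point is the order of its stabilizer. Let $\mathcal F_\tau$ be the family of paths in $\Omega_+$ from $(\Lambda_\tau\cap Y)C_1$ to $\Gamma_\tau C_2$. As $1+\kappa=d\kappa$, we obtain
\begin{equation}\label{modulus}
\md\mathcal F_\tau\ge ce^{d\kappa\tau},
\end{equation}
with $c$ independent of $C_1$, $C_2$ and $\tau$.

The orbits of $H$ are closed in $\Omega$. If $H$ is not transitive on the connected set $\Omega_+$, it therefore has infinitely many orbits there. We can then choose $x_1,x_2\in\Omega_+$ with $U(x_j)=1$ and $x_1\notin H\pi(\Gamma)x_2$. Take $C_j=\{\delta_\tau(x_j):0\le\tau\le\tau_0\}$. The compact set $YC_1$ has positive distance from $H\pi(\Gamma)x_2$, which contains every $\Gamma_\tau C_2$. So $\md\mathcal F_\tau$ is bounded, contradicting \eqref{modulus}.

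Thus $H$ is transitive on $\Omega_+$. It acts freely, because it has no non-trivial compact subgroup. Hence $\dim N=d-1$, and $\Omega$ has two components by the Jordan--Brouwer theorem.

Let $M_+$ be the subgroup of $M$ that preserves $\Omega_+$. The stabilizer of a point of $\Omega_+$ is a compact complement to $N$ in $N\rtimes M_+$. Maximal compact subgroups are conjugate, so $M_+$ fixes a point $x_+\in\Omega_+$ with $U(x_+)=1$. Identify $\Omega_+$ with $H$ through $x_+$, and give $H$ and $N$ left-invariant metrics that are also $M_+$-invariant.

Take $C_1=\{\delta_\tau(x_+):0\le\tau\le\tau_0\}$ and $C_2=nC_1$ with $n\in N$. By Lemma \ref{orbit}, for $\ell\le1$ the paths of Riemannian length at least $\ell$ that start in $YC_1$ have modulus at most $C\ell^{-d}$. So \eqref{modulus} shows that $\Gamma_\tau(nC_1)$ comes within distance $Ce^{-\kappa\tau}$ of $C_1$, for every $n$. Thus the quotient of $N$ by the stabilizer of $\Omega_+$ in $\Gamma_\tau$ has diameter at most $Ce^{-\kappa\tau}$. Since $[\Gamma_\tau:\Lambda_\tau]$ is constant,
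\[\diam(\Lambda_\tau\backslash N)\le\varepsilon:=Ce^{-\kappa\tau},\qquad\operatorname{vol}(\Lambda_\tau\backslash N)\approx\varepsilon^{d-1}.\]

Suppose that $\Lambda_\tau$ has a non-trivial element of length $\ell<\varepsilon$. Its powers give at least $\varepsilon/\ell$ disjoint fundamental domains in a ball of radius $2\varepsilon$. Comparing volumes, we get $\ell\ge c\varepsilon$. Now $\Lambda_\tau$ is generated by elements of length at most $3\varepsilon$. Their commutators have length $O(\varepsilon^2)$, and so are trivial for large $\tau$. Hence $\Lambda$, and with it $N$, is abelian. The bound $\ell\ge c\varepsilon$ is \eqref{short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $E=\R^d$. By Lemma \ref{orbit}, the map $\Theta(n)=n(0)$ is quasiconformal from $N$ onto $\R^d$. It conjugates $M\times\{\delta_\tau\}$ to a group of automorphisms of $N$ with bounded dilatation. So all eigenvalues of the derivation $D$ have the same positive real part. Brackets lie in the generalized eigenspaces with twice this real part, so $N$ is abelian. The linear action of $M\times\{\delta_\tau\}$ is bounded modulo scalars, and so is conformal for some inner product on $N$.

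Hence $\Theta$ conjugates $G$ to a group of similarities, and $\ker\chi$ to a group of isometries. By Lemma \ref{galois}, $h=L\circ\Theta$ gives an affine model of Latt\`es type. After a reflection if necessary, it is quasiregular.

Now suppose that $E\ne\R^d$, and let $x_+$ be as in the last proof. If some $m\in M$ interchanges $\Omega_+$ and $\Omega_-$, put $x_-=m(x_+)$. Otherwise choose $x_-\in\Omega_-$ in the same way as $x_+$. Then $M$ permutes $x_+$ and $x_-$. Define $\Theta:N\times\R\to\R^d$ by
\[\Theta(n,0)=n(0),\qquad\Theta(n,\pm e^{\kappa\tau})=n\delta_\tau(x_\pm).\]
This is a continuous bijection, and hence a homeomorphism. In these coordinates the element $n_0m\delta_\tau$ of $G$ is the affine map
\begin{equation}\label{action}
(n,\rho)\longmapsto\big(n_0+\operatorname{Ad}(m)e^{\tau D}n,\ \pm e^{\kappa\tau}\rho\big).
\end{equation}
For an $M$-invariant inner product on $N$, the group $\Gamma$ acts by isometries and is cocompact on $N\times\{0\}$. The maps $\hat f_i$ have $\tau=\log\deg f_i>0$, so they are expanding. By Lemma \ref{galois}, $h=L\circ\Theta$ gives an affine model, and $J=h(N\times\{0\})$. By Lemma \ref{fatou}, $h$ omits two points if $\Gamma$ preserves both half-spaces, and one point otherwise.
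\end{proof}

\section{Proof of Theorem \ref{C}}

We use the six exponentials theorem \cite{Wa}. It states that if $x_1,x_2$ are linearly independent over $\mathbb Q$, and so are $y_1,y_2,y_3$, then one of the six numbers $e^{x_iy_j}$ is transcendental. The four exponentials conjecture is the same statement with only $y_1,y_2$.

\begin{proof}[Proof of Theorem \ref{C}]
Case (i) was settled in the last proof, so let $E\ne\R^d$. Number the maps so that $\deg f_1$ and $\deg f_2$ are independent. The element $A_i$ acts on $N=\R^{d-1}$ by
\[P_i=\operatorname{Ad}(m_i)e^{\tau_iD},\qquad m_i\in M,\quad\tau_i=q\log\deg f_i .\]
It maps $\Lambda$ into itself, so $P_i$ is an integer matrix in a basis of $\Lambda$.

Let $D_0$ be the nilpotent part of $D$. The unipotent part of $P_i$ is $e^{\tau_iD_0}$, and it is a rational matrix. So $\tau_1D_0$ and $\tau_2D_0$ are rational matrices. As $\tau_1/\tau_2$ is irrational, $D_0=0$. Thus $D$ and the $P_i$ are semisimple.

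Let $\sigma=\sigma_1\ge\dots\ge\sigma_{d-1}$ be the real parts of the eigenvalues of $D$. Their sum is $1$. The eigenvalues of $P_i$ have moduli $e^{\tau_i\sigma_j}$, so every number $(\deg f_i)^{\sigma_j}$ is algebraic.

If all the $\sigma_j$ are equal, they equal $\kappa$. Then the maps $\operatorname{Ad}(m)e^{\tau(D-\kappa)}$ form a bounded group, and so preserve an inner product. For this inner product the maps \eqref{action} are similarities. The hyperbolic metric of each half-space is $H$-invariant, so $\Theta$ is quasiconformal on each half-space by Lemma \ref{orbit}. A hyperplane is removable for quasiconformal homeomorphisms. Hence, after a reflection if necessary, the model is quasiregular.

Suppose from now on that the $\sigma_j$ are not all equal, so that $\sigma>\kappa$. Let $V\subset N$ be the sum of the eigenspaces of $D$ with real part $\sigma$. It is also the sum of the eigenspaces of $P_1$ of largest modulus. A vector $\lambda\in V$ satisfies $|e^{-\tau D}\lambda|\le Ce^{-\sigma\tau}$. By \eqref{short}, $V$ contains no non-zero vector of $\Lambda$, and so $V$ is not a rational subspace.

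If $\sigma$ were rational, then for each eigenvalue $\alpha$ of $P_1$ of largest modulus some power of $\alpha\bar\alpha$ would be an integer. Applying a Galois automorphism to this relation shows that all conjugates of $\alpha$ have largest modulus too. This would make $V$ rational. So $\sigma$ is irrational, which proves the last assertion of the theorem. The six exponentials theorem, applied to $1,\sigma$ and three independent numbers $\log\deg f_i$, now gives case (iii).

It remains to show that $d$ is odd, and we may assume that $d\ge4$. Let $\Gamma_+$ be the stabilizer of $\Omega_+$ in $\Gamma$, and let $W$ be the finite group of its linear parts on $N$. The elements of $W$ are rational matrices. The end $\rho\to\infty$ of $(N/\Gamma_+)\times(0,\infty)$ is mapped homeomorphically by $h$ onto a punctured neighbourhood of a point of $Z$. So $N/\Gamma_+$ has the real cohomology of $\mathbb S^{d-1}$. This space is a finite quotient of the torus $N/\Lambda$, and its cohomology consists of the $W$-invariant alternating forms on $N$. Hence there is no non-zero invariant form of degree $1,\dots,d-2$.

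The matrix $P_1$ normalizes $W$, so some power $P$ of it commutes with $W$. A non-real eigenvalue of $P$ would give a $W$-invariant complex structure on a direct summand of $N$, and hence a non-zero invariant $2$-form. So the eigenvalues are real. After squaring $P$, they are the numbers $\alpha_j=a^{\sigma_j}$, where $a=\det P>1$ is an integer.

By the six exponentials theorem, the $\sigma_j$ span a space of dimension at most two over $\mathbb Q$. The $\alpha_j$ therefore generate a free abelian group of rank at most two. The Galois group acts on it as a finite group that fixes $a$, and so through a group of order at most two. Since $V$ is not rational, $\alpha_1$ is a quadratic irrational.

The eigenspaces of $\alpha_1$ and of its conjugate are Galois conjugate. They have the same dimension, and each element of $W$ has the same determinant $\pm1$ on both. The volume form of their sum, extended by zero on the other eigenspaces, is thus $W$-invariant. So this sum is all of $N$, and $d-1$ is even. This proves case (ii).
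\end{proof}

\section{Examples}\label{ex}

\begin{enumerate}
\item The inequality in Theorem \ref{A} is sharp. In the plane, $f(z)=z^2$ commutes with the winding map $g(z)=z^2/|z|$, and $\deg g=K_I(g)=2$. The Julia set of $f$ is the unit circle. The map $g$ preserves every circle centred at $0$, so $\J(g)$ is empty.

\item All three types in Theorem \ref{B} occur in every dimension. Mayer \cite{Ma1,Ma2} constructed quasiregular quotient maps $h$ of each type under which dilations $x\mapsto ax$ by odd integers $a\geq3$ descend to uniformly quasiregular maps. These maps commute. They have degree $a^d$ in the Latt\`es type and $a^{d-1}$ in the other two types. Distinct odd primes $a$ therefore give any number of independent degrees.

\item For $d\ge3$ there are uniformly quasiregular maps whose Julia set is a Cantor set \cite{IM} or a line segment \cite{FM}, and maps with infinitely many Fatou components \cite{MP}. By Theorem \ref{B}, any non-injective uniformly quasiregular map that commutes with such a map $f$ has a degree that is a rational power of $\deg f$. The pair $f,f^2$ shows that the hypothesis on the degrees cannot simply be dropped from that theorem.
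\end{enumerate}

\end{document}
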